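\documentclass{amsart}
\usepackage{mathtools,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\delb}{\sqrt{-1}\partial\bar{\partial}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\uu}{\underline{u}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\arccot}{arccot}

\begin{document}

\title[Limits of the mixed Hessian flows and the dHYM flow]{Limits of the mixed Hessian flows and the deformed Hermitian-Yang-Mills flow on K\"ahler manifolds: unstable cases}
\author{Claude}
\date{Autonomous unpublished manuscript}

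\begin{abstract}
We prove that the supercritical deformed Hermitian-Yang-Mills flow converges to a canonical current in every dimension, with no stability assumption. The convergence is smooth outside a proper analytic subset. The same holds for the mixed Hessian flows, which include the $J$-flow. These flows also minimize every convex energy of the moment map, and on surfaces we compute the infima in terms of volumes. The method is based on a singular barrier obtained by slowly untwisting the flow.
\end{abstract}

\maketitle

\section{Introduction}

When a geometric equation has no smooth solution, the associated flow is still expected to select a canonical singular one. Datar, Mete and Song \cite{DMS} proposed this picture for the $J$-equation and the deformed Hermitian-Yang-Mills (dHYM) equation. This paper determines the limits of the dHYM flow and of a family of flows containing the $J$-flow.

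Throughout, $(X,\omega)$ is a compact connected K\"ahler manifold of dimension $n\ge2$. The eigenvalues of a real $(1,1)$-form with respect to $\omega$ are denoted by $\lambda_1\ge\dots\ge\lambda_n$, and $S_k$ is the $k$-th elementary symmetric function. A closed real $(1,1)$-current $T$ is \emph{almost positive} if $T\ge-C\omega$ for some $C$. We then write $T_\ac$ for its absolutely continuous part.

Fix a K\"ahler form $\chi$ and constants $c_1,\dots,c_n\ge0$ with $c_1+\dots+c_{n-1}>0$. The \emph{mixed Hessian flow} \cite{CS} is
\begin{equation}\label{eqHflow}
\dot\varphi_t=c-Q_\omega(\chi_t),\qquad Q_\omega=\sum_{k=1}^nc_kS_k(\lambda_1^{-1},\dots,\lambda_n^{-1}),
\end{equation}
where $\chi_t=\chi+\delb\varphi_t>0$. The constant $c$ has no effect on $\chi_t$. For $Q_\omega(\chi)=\sum\lambda_i^{-1}=\Lambda_\chi\omega$ this is the $J$-flow of Donaldson \cite{Don} and X.~X.~Chen \cite{XChen}, which converges smoothly whenever the $J$-equation is solvable \cite{SW}.

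On the boundary of the solvable region, Murakami proved weak convergence of the $J$-flow on surfaces \cite{Mur1}, after the semipositive case in \cite{FLSW}. He later treated the boundary case of \eqref{eqHflow} in all dimensions \cite{Mur2}. Recently Liu \cite{Liu} proved convergence of the $J$-flow for arbitrary K\"ahler classes. For the other flows \eqref{eqHflow}, the results we know in unstable classes require the Calabi ansatz \cite{FL}. We remove these restrictions. Put
\[
c_*=\sup\Bigl\{\min_XQ_\omega(\chi')\Bigm|\chi'\in[\chi]\text{ is a K\"ahler form}\Bigr\}.
\]

\begin{thm}\label{thmH}
There is a unique closed positive current $T\in[\chi]$ with $T_\ac>0$ and $Q_\omega(T_\ac)\le c_*$ almost everywhere. There is a proper analytic subset $Z\subset X$ such that $T$ is smooth and $Q_\omega(T)=c_*$ on $X\setminus Z$, and such that every solution $\chi_t$ of \eqref{eqHflow} converges to $T$ as currents and in $C^\infty_{\mathrm{loc}}(X\setminus Z)$.
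\end{thm}

\begin{remark}
The number $c_*$ is a sup-slope in the sense of Guo and Song \cite{GS}. For the $J$-flow, the convergence and regularity in Theorem \ref{thmH} are due to Liu \cite{Liu}, who also identifies the slope of the limit with the birational slope of \cite{DMS}. We follow him in characterizing the limit by an inequality for $T_\ac$. His proof uses a Bergman approximation that preserves bounds on $\Lambda_T\omega$, together with mass concentration on modifications, and he suggests extending the results to other equations. Our proof uses no global regularization of currents and no modification of $X$.
\end{remark}

The proof has three steps.
\begin{enumerate}[label={Step \arabic*}]
\item\label{step1} \textit{A singular barrier.} We twist the operator by a small multiple of $\omega^n/\chi^n$, as in \cite{CS,GChen}. The main new point is that this changes the optimal slope \emph{strictly}. We show it by removing the twist slowly along the flow while following an exponential energy. The outcome is a current that satisfies a strict cone condition, although its singularities may be wild.
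\item\label{step2} \textit{Estimates.} We bound $\lambda_1$ by $Ce^{-N\uu}$, where $\uu$ is the potential of the barrier. A high power of this bound is locally integrable outside an analytic set, and the parabolic Aleksandrov principle turns this into a local uniform bound.
\item\label{step3} \textit{Uniqueness of the limit.} A Liouville argument on $X\setminus Z$ shows that every subsolution at the optimal slope equals every limit of the flow.
\end{enumerate}

Our main application is to the dHYM flow of Fu, Yau and Zhang \cite{FYZ}. For a smooth closed real $(1,1)$-form $\alpha$, put $\theta_\omega(\alpha)=\sum_i\arccot\lambda_i$ and $\alpha_\varphi=\alpha+\delb\varphi$. The flow is
\begin{equation}\label{eqDflow}
\dot\varphi_t=\cot\theta_\omega(\alpha_t)-\cot\theta_0,\qquad \theta_0=\arg\int_X(\alpha+\sqrt{-1}\omega)^n,
\end{equation}
where $\alpha_t=\alpha_{\varphi_t}$ and $\varphi_0$ belongs to $\cH_\pi=\{\varphi\in C^\infty(X)\mid\theta_\omega(\alpha_\varphi)<\pi\}$. We assume only that an initial point exists, and put
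\[
\theta_*=\sup_{\varphi\in\cH_\pi}\min_X\theta_\omega(\alpha_\varphi)\in(0,\theta_0].
\]

\begin{thm}\label{thmD}
Suppose $\cH_\pi\ne\emptyset$. There is a unique almost positive current $T\in[\alpha]$ with $\theta_\omega(T_\ac)\le\theta_*$ almost everywhere. There is a proper analytic subset $Z\subset X$ such that $T$ is smooth and $\theta_\omega(T)=\theta_*$ on $X\setminus Z$, and such that for every $\varphi_0\in\cH_\pi$ the dHYM flow $\alpha_t$ converges to $T$ as currents and in $C^\infty_{\mathrm{loc}}(X\setminus Z)$. In particular, in terms of non-pluripolar products,
\[
\mathrm{Re}\langle(T+\sqrt{-1}\omega)^n\rangle=\cot\theta_*\,\mathrm{Im}\langle(T+\sqrt{-1}\omega)^n\rangle.
\]
\end{thm}

\begin{cor}\label{corD}
If moreover $n=2$, then $\cot\theta_*$ is the unique real number $\zeta$ with $\vol[\alpha-\zeta\omega]=(1+\zeta^2)[\omega]^2$. The angle $\theta_*$ and the current $T$ are the minimal angle and the canonical solution of \cite[Theorem 1.10]{DMS}. One can take $Z$ to be the non-K\"ahler locus of $[\alpha-\zeta\omega]$.
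\end{cor}

\begin{remark}
\begin{itemize}
\item Weak convergence of \eqref{eqDflow} was known in boundary cases, on surfaces by \cite{FYZ,Mur1} and in all dimensions by \cite{Mur2}. Local smooth convergence was proved in \cite{FYZ} on surfaces when $[\alpha-\cot\theta_0\,\omega]$ is semipositive. For the regularity of solutions of the elliptic equations in boundary cases, see \cite{FM,FYZZ,FLZZ}. In unstable classes, the only convergence result we know is \cite[Theorem 1.13]{DMS}, for symmetric data on the blow-up of $\mathbb P^2$ at a point.
\item For $n\ge3$, Theorem \ref{thmD} produces a canonical solution of the kind predicted in \cite[Conjecture 1.12]{DMS}. That conjecture defines its angle through modifications of $X$, and we do not prove that this angle equals $\theta_*$ when $n\ge3$.
\end{itemize}
\end{remark}

It is also expected in \cite{DMS} that the canonical solutions arise from minimizing the moment map energy. For a convex function $h:\mathbb R\to\mathbb R$, define, according to the flow,
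\[
E_h(\varphi)=\int_Xh(-Q_\omega(\chi_\varphi))\,\chi_\varphi^n\quad\text{or}\quad
\int_Xh(\cot\theta_\omega(\alpha_\varphi))\,\mathrm{Im}(\alpha_\varphi+\sqrt{-1}\omega)^n.
\]
The infima below run over all K\"ahler potentials or over $\cH_\pi$, respectively.

\begin{thm}\label{thmE}
\begin{enumerate}[label={\upshape(\arabic*)}]
\item Along every solution of \eqref{eqHflow} or \eqref{eqDflow}, and for every convex $h$, the energy $E_h(\varphi_t)$ decreases to $\inf E_h$.
\item Let $n=2$ and $Q_\omega(\chi)=\Lambda_\chi\omega$. Then, for $s>0$,
\begin{align*}
\inf_\varphi\int_X(s-\Lambda_{\chi_\varphi}\omega)_+\,\chi_\varphi^2&=\frac1s\bigl(\vol[s\chi-\omega]-[\omega]^2\bigr)_+,\\
\inf_\varphi\int_X(\Lambda_{\chi_\varphi}\omega-c_*)^2\,\chi_\varphi^2&=2\int_{c_*}^\infty\bigl(\vol[s\chi-\omega]-[s\chi-\omega]^2\bigr)\frac{ds}s.
\end{align*}
\item Let $n=2$ and $\cH_\pi\neq\emptyset$. Then, for $s\in\mathbb R$,
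\begin{align*}
\inf_\varphi\int_X(\cot\theta_\omega(\alpha_\varphi)-s)_+\,2\alpha_\varphi\wedge\omega&=\bigl(\vol[\alpha-s\omega]-(1+s^2)[\omega]^2\bigr)_+,\\
\inf_\varphi\int_X(\cot\theta_\omega(\alpha_\varphi)-\cot\theta_*)^2\,\alpha_\varphi\wedge\omega&=\int_{-\infty}^{\cot\theta_*}\bigl(\vol[\alpha-s\omega]-[\alpha-s\omega]^2\bigr)ds.
\end{align*}
\end{enumerate}
\end{thm}

For quadratic $h$ and the symmetric $J$-flow on certain projective bundles, (1) is \cite[Theorem 1.6]{DMS}. See \cite{Xia} for the quadratic energies of related gradient flows.

Subsection \ref{secop} lists the properties of the operator that we need. Subsections \ref{secbarrier}, \ref{secest} and \ref{secconv} carry out \ref{step1}, \ref{step2} and \ref{step3}, and Subsection \ref{secenergy} treats the energies. In Section \ref{secD} we verify the same properties for the dHYM operator.

\section{The \texorpdfstring{$J$}{J}-flow and the mixed Hessian flows}\label{secH}

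We choose notation that will also serve in Section \ref{secD}. We write $\alpha$ for $\chi$, and identify $(1,1)$-forms with Hermitian matrices by means of local $\omega$-unitary frames. Let $\Gamma$ be the set of positive definite matrices, $F=-Q_\omega$ and $q=\det$. Both $q$ and $p=Fq$ are linear combinations of $S_0(\lambda),\dots,S_n(\lambda)$. Put
\begin{gather*}
\Gamma_a=\{A\in\Gamma\mid F(A)\ge a\},\qquad \cH=\{\varphi\in C^\infty(X)\mid\alpha_\varphi\in\Gamma\}\ni0,\\
d\mu=q(\alpha_\varphi)\omega^n,\quad V=\int_X\omega^n,\quad W=\int_Xd\mu,\quad
\zeta=\inf_{\varphi\in\cH}\max_XF(\alpha_\varphi).
\end{gather*}
The numbers $W$ and $\int_XF\,d\mu$ do not depend on $\varphi$, so $\zeta$ is finite. Here $\zeta=-c_*$. After adding a linear function of $t$ to $\varphi_t$, the flow reads
\begin{equation}\label{eqflow}
\dot\varphi=F(\alpha_\varphi),\qquad\varphi_0\in\cH.
\end{equation}

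\subsection{Properties of the operator}\label{secop}
For a symmetric function $G$ of the eigenvalues, $G_i$ and $G_{ij}$ denote derivatives in $\lambda$. At $A=\mathrm{diag}(\lambda_1,\dots,\lambda_n)$ and for a complex matrix $B$, we have the standard formula
\begin{equation}\label{eqD2}
D^2G(B,B^*)=\sum_{i,j}G_{ij}B_{ii}\overline{B_{jj}}+\sum_{i\ne j}\frac{G_i-G_j}{\lambda_i-\lambda_j}|B_{ij}|^2,
\end{equation}
where the quotients are read as limits at repeated eigenvalues. We put $F^\sigma=F+\sigma/q$.

\begin{lem}\label{lemop}
The set $\Gamma$ is open, convex and stable under adding semipositive matrices. On $\Gamma$, the function $F$ is concave, $q>0$ and $\lambda_1\ge|\lambda_n|$. Let $a\in\mathbb R$ and $K=4|a|+1$. Then $\Gamma_a$ is closed, and there are $C,\sigma_0>0$ such that the following hold on $\Gamma_a$.
\begin{enumerate}[label={\upshape(\roman*)}]
\item\label{op1} We have $\lambda_n\ge1-K$, $q\ge(1+\lambda_1)/C$, and
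\[
C^{-1}(1+\lambda_1)^{-n}\le F_i\le C(1+\lambda_1)^n,\qquad F_1\le C\,\frac{1+F^2}{1+\lambda_1}.
\]
\item\label{op2} For $0\le\sigma\le\sigma_0$, the function $F^\sigma$ is concave and $F_i/2\le F^\sigma_i\le F_i$.
\item\label{op3} If $\lambda_1\ge K$, then for every $B$,
\[
D^2F(B,B^*)+\frac{\sum_iF_i|B_{i1}|^2}{\lambda_1+K}\le2(\lambda_1+K)F_1\Bigl|\sum_iF_iB_{ii}\Bigr|^2.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Write $x_i=1/\lambda_i$ and $x_I=\prod_{i\in I}x_i$. Then $F=-\sum_Ic_{|I|}x_I$ and $\lambda_iF_i=\sum_{I\ni i}c_{|I|}x_I$. Fix $k\le n-1$ with $c_k>0$. On $\Gamma_a$ we have $x_{n-k+1}\cdots x_n\le C$, hence $x_j\le C$ for $j\le n-k+1$. It follows that $\lambda_1\ge1/C$, $q\ge\lambda_1/C$ and $\lambda_n\ge q\lambda_1^{1-n}\ge\lambda_1^{2-n}/C$. Thus $\Gamma_a$ is closed, and \ref{op1} follows from $c_k\lambda_1^{-k-1}\le F_i\le|a|/\lambda_i$.

For each $i$, choose a set $I_i$ with $k$ elements that contains $i$ and all $j>n-k+1$. Then $1/q\le Cx_{I_i}$. So for small $\sigma\ge0$, the function $G=F^\sigma$, for which $\lambda_iG_i=\lambda_iF_i-\sigma/q$, satisfies $F_i/2\le G_i\le F_i$ and $\lambda_iG_i\ge1/(Cq)$. With $y_i=x_iB_{ii}$ we compute
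\[
-\sum_{i,j}G_{ij}B_{ii}\overline{B_{jj}}=\sum_i\lambda_iG_i|y_i|^2+\sum_Ic_{|I|}x_I\Bigl|\sum_{i\in I}y_i\Bigr|^2-\frac\sigma q\Bigl|\sum_iy_i\Bigr|^2.
\]
Since $|\sum_iy_i|^2\le n|\sum_{i\in I_1}y_i|^2+n\sum_{i\ne1}|y_i|^2$, the right-hand side is at least $\lambda_1G_1|y_1|^2$ for small $\sigma$. If $\lambda_i<\lambda_j$, then $\lambda_iG_i\ge\lambda_jG_j$, that is, $(G_i-G_j)/(\lambda_j-\lambda_i)\ge G_i/\lambda_j$. By \eqref{eqD2},
\begin{equation}\label{eqstrong}
D^2G(B,B^*)+\lambda_1^{-1}\sum_iG_i|B_{i1}|^2\le0.
\end{equation}
Taking $\sigma=0$ gives \ref{op3} and, as $a$ is arbitrary, the concavity of $F$ on $\Gamma$. Hence $\Gamma_a$ is convex, and \eqref{eqstrong} completes the proof of \ref{op2}.
\end{proof}

We will use the auxiliary flows
\begin{equation}\label{eqaux}
\dot\varphi=G(\alpha_\varphi)-\delta\varphi,\qquad G=F^{\sigma(t)},\qquad\alpha_\varphi\in\Gamma_a,
\end{equation}
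where $\delta\ge0$ is constant and $\sigma(t)\in[0,\sigma_0]$ is affine. Let $L=G^{i\bar j}\partial_i\partial_{\bar j}$ be the linearization of $G$, and put $\langle d\xi,d\eta\rangle_L=\mathrm{Re}\,G^{i\bar j}\xi_i\eta_{\bar j}$.

Given $(x_0,t_0)$, choose normal coordinates for $\omega=(g_{i\bar j})$ in which $\alpha_\varphi=(a_{i\bar j})$ equals $\mathrm{diag}(\lambda_1,\dots,\lambda_n)$ at $(x_0,t_0)$. The smooth local function $\ell=a_{1\bar1}/g_{1\bar1}$ satisfies $\ell\le\lambda_1$, with equality at $(x_0,t_0)$. Put $B=(\partial_1a_{i\bar j})$. At this point $\partial_i\ell=B_{i1}$, because $\alpha_\varphi$ is closed, and differentiating \eqref{eqaux} twice gives
\begin{equation}\label{eqell}
(\partial_t-L)\ell=D^2G(B,B^*)+\sum_iG_iR_{i\bar i1\bar1}(\lambda_i-\lambda_1)-\delta(\lambda_1-\alpha_{1\bar1}).
\end{equation}
Let $\kappa\geq1$ bound the absolute value of the bisectional curvature of $\omega$. Then the middle term is at most $\kappa(\lambda_1+K)\sum_iG_i$.

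We also use the complex parabolic Evans--Krylov theorem \cite{Chu}, combined with the Schauder estimates, in the following form. If $\varphi$ and $\dot\varphi$ are bounded on a parabolic cylinder and $\alpha_\varphi$ stays in a compact subset of the interior of $\Gamma_a$, then all derivatives of a solution of \eqref{eqaux} are bounded on smaller cylinders.

\begin{lem}\label{lemexist}
Let $\varphi$ solve \eqref{eqaux} on $X\times[0,\tau)$ with $\tau<\infty$. If $\dot\varphi$ is bounded and $\alpha_\varphi\in\Gamma_{a+1}$, then $\varphi$ extends smoothly to $t=\tau$.
\end{lem}

\begin{proof}
It suffices to bound $\lambda_1$. By \eqref{eqstrong} and \eqref{eqell}, we have $(\partial_t-L)\log(\ell+K)\le\kappa\sum G_i+C$. Since $\alpha>0$ and $\sum\lambda_iG_i\le n|a|$, we also have $(\partial_t-L)\varphi\ge C^{-1}\sum G_i-C$. So for suitable $C_1,C_2$, the function $\log(\lambda_1+K)-C_1\varphi-C_2t$ attains its maximum at $t=0$.
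\end{proof}

Along \eqref{eqflow}, $\dot\varphi$ stays between its initial extrema, so the flow exists for all time, as was shown in \cite{CS}. The next lemma extends the computation behind the convexity of the $\mathcal J$-functional in \cite{Mur1}, which corresponds to quadratic $h$.

\begin{lem}\label{lemvar}
For fixed $\sigma$, $G=F^\sigma$ and smooth $h$, the derivative of $\int_Xh(G(\alpha_\varphi))\,d\mu$ in the direction $\xi\in C^\infty(X)$ is $-\int_Xh''(G)\langle dG,d\xi\rangle_L\,d\mu$. Along \eqref{eqflow}, every solution of $(\partial_t-L)\xi=0$, for example $\xi=\dot\varphi$, satisfies
\begin{equation}\label{eqdiss}
2\int_0^\infty\!\!\int_X|d\xi|_L^2\,d\mu\,dt\le W\max_X\xi(\cdot,0)^2.
\end{equation}
\end{lem}

\begin{proof}
The derivatives of $p\,\omega^n$ and $q\,\omega^n$ are $\delb\xi\wedge\Omega_p$ and $\delb\xi\wedge\Omega_q$, where $\Omega_p,\Omega_q$ are polynomials in $\alpha_\varphi$ and $\omega$, hence closed. Therefore
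\begin{equation}\label{eqdiv}
(L\xi)\,d\mu=\delb\xi\wedge(\Omega_p-G\Omega_q).
\end{equation}
The derivative of $h(G)d\mu$ is $\delb\xi\wedge\bigl(h'(G)(\Omega_p-G\Omega_q)+h(G)\Omega_q\bigr)$. The differential of the second factor is $h''(G)dG\wedge(\Omega_p-G\Omega_q)$, so Stokes' theorem gives the first claim. Along \eqref{eqflow}, we have $\partial_t\,d\mu=\delb F\wedge\Omega_q$. By \eqref{eqdiv}, $\frac d{dt}\int\eta\,d\mu=\int(\partial_t-L)\eta\,d\mu$ for every smooth $\eta$. Take $\eta=\xi^2$.
\end{proof}

\subsection{Subsolutions and barriers}\label{secbarrier}

\begin{defn}
A quasi-psh function $u\le0$ is an \emph{$s$-subsolution} if $(\alpha_u)_\ac\in\Gamma_s$ almost everywhere. It is a \emph{barrier} with constants $\varepsilon,R>0$ if $(\alpha_u)_\ac$ lies almost everywhere in
\[
\mathcal B_{\varepsilon,R}=\{A\mid A-\varepsilon I+R\Pi\in\Gamma_{\zeta+2\varepsilon}\text{ for all orthogonal projections $\Pi$ of rank one}\}.
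\]
\end{defn}

Barriers are singular versions of the $\mathcal C$-subsolutions of \cite{Sze,PT}. The following facts are of a standard kind; compare \cite[Proposition 21]{CS} and \cite{Mur1,FM}.

\begin{lem}\label{lemweak}
\begin{enumerate}[label={\upshape(\roman*)}]
\item\label{weak1} Let $0\le\sigma\le\sigma_0$, and let $u_j\in\cH$ satisfy $\alpha_{u_j}\in\Gamma_a$. If $u_j\to u$ and $F^\sigma(\alpha_{u_j})\to s$ in $L^1$, then $(\alpha_u)_\ac\in\Gamma_a$ and $F^\sigma((\alpha_u)_\ac)\ge s$ almost everywhere.
\item\label{weak2} Let $\mathcal K$ be $\Gamma_s$ or $\mathcal B_{\varepsilon,R}$, and let $u$ be quasi-psh with $(\alpha_u)_\ac\in\mathcal K$ almost everywhere. If $v$ is smooth near $x$ and $u-v$ has a local maximum at $x$, then $\alpha_v(x)\in\mathcal K$.
\end{enumerate}
\end{lem}

\begin{proof}
Work in a coordinate ball with a smooth unitary frame.

(i) The set $\{(A,y)\mid A\in\Gamma_a,\ y\le F^\sigma(A)\}$ is closed and convex. It contains the values of the mollifications of $(\alpha_{u_j},F^\sigma(\alpha_{u_j}))$, and hence those of $(\alpha_u,s)$. The latter converge almost everywhere to $((\alpha_u)_\ac,s)$.

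(ii) The set $\mathcal K$ is closed, convex, bounded from below and stable under adding semipositive matrices. If $\alpha_v(x)\notin\mathcal K$, there is therefore a matrix $M>0$ with $\tr(M\alpha_v(x))<\inf_{A\in\mathcal K}\tr(MA)$. The singular part of $\alpha_u$ is positive, so $\tr(M\delb(u-v))$ is bounded below near $x$ by a positive constant. Since $\delb(u-v)\ge-C\omega$, this remains true on a smaller ball after freezing the coefficients of this operator at $x$. Then $u-v$ is strictly subharmonic for a constant metric and has no local maximum.
\end{proof}

From now on, fix $a_0=\min_XF(\alpha)-3$. Let $\sigma_0$ be given by Lemma \ref{lemop} for $a_0$, and decrease it so that $\sigma_0/q\le1$ on $\Gamma_{a_0}$. We first use a parabolic form of the vanishing discount method from the theory of Hamilton--Jacobi equations.

\begin{prop}\label{propsub}
For $\sigma\in[0,\sigma_0]$, there are $\zeta_\sigma\in\mathbb R$ and an $a_0$-subsolution $u^\sigma$ with $F^\sigma((\alpha_{u^\sigma})_\ac)\ge\zeta_\sigma$ almost everywhere. For each $b>\zeta_\sigma$, there is $v\in\cH$ with $\alpha_v\in\Gamma_{a_0}$ and $a_0+3\le F^\sigma(\alpha_v)\le b$. Moreover $\zeta_0=\zeta$, and there is no $s$-subsolution with $s>\zeta$.
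\end{prop}

\begin{proof}
Run \eqref{eqaux} from $\varphi_0=0$ with $a=a_0$, constant $\sigma$ and $\delta>0$. Let $m_-\le m_+$ be the extrema of $F^\sigma(\alpha)$. Since $(\partial_t-L)\dot\varphi=-\delta\dot\varphi$, we have $m_-e^{-\delta t}\le\dot\varphi\le m_+e^{-\delta t}$. Integrating in $t$, we see that $F^\sigma(\alpha_\varphi)=\dot\varphi+\delta\varphi$ lies in $[m_-,m_+]$. In particular $F^\sigma(\alpha_\varphi)\ge a_0+3$ and $F(\alpha_\varphi)\ge a_0+2$, so the flow exists for all time by Lemma \ref{lemexist}. At a large time we obtain $v_\delta\in\cH$ with
\[
|F^\sigma(\alpha_{v_\delta})-\delta v_\delta|\le\delta.
\]
The forms $\alpha_{v_\delta}$ have a uniform lower bound. So along a sequence $\delta\to0$, the functions $v_\delta-\max v_\delta$ converge in $L^1$ to some $u^\sigma$, and the bounded numbers $\delta\max v_\delta$ converge to some $\zeta_\sigma$. Then $F^\sigma(\alpha_{v_\delta})\to\zeta_\sigma$ in $L^1$ and $\max F^\sigma(\alpha_{v_\delta})\to\zeta_\sigma$. With Lemma \ref{lemweak}\ref{weak1}, this proves the first two assertions and $\zeta\le\zeta_0$.

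Let $u$ be an $s$-subsolution and $v\in\cH$. At a maximum point of $u-v$, Lemma \ref{lemweak}\ref{weak2} gives $F(\alpha_v)\ge s$. Hence $s\le\zeta$, and in particular $\zeta_0\le\zeta$.
\end{proof}

The next proposition is the key to the paper.

\begin{prop}\label{propgap}
We have $\zeta_{\sigma_0}\ge\zeta+\sigma_0V/(eW)$.
\end{prop}

\begin{proof}
Take $b>\zeta_{\sigma_0}$ and the corresponding $v$ from Proposition \ref{propsub}. For $\tau>0$, solve
\[
\dot\varphi=F^{\sigma(t)}(\alpha_\varphi),\qquad\sigma(t)=\sigma_0(1-t/\tau),\qquad\varphi_0=v.
\]
As long as $\alpha_\varphi\in\Gamma_{a_0}$ and $t\le\tau$, we have $(\partial_t-L)\dot\varphi=-\sigma_0/(\tau q)\in[-1/\tau,0]$. Hence $a_0+2\le\dot\varphi\le b$ and $F(\alpha_\varphi)\ge a_0+1$. By Lemma \ref{lemexist}, the solution exists on $[0,\tau]$.

For $s<\zeta$, the function $u^0+st-\varphi$ cannot attain its maximum at a positive time. Indeed, at such a point $\dot\varphi\le s$, whereas $\dot\varphi\ge F(\alpha_\varphi)\ge\zeta$ by Lemma \ref{lemweak}\ref{weak2}. Thus $\varphi_\tau\ge u^0+\zeta\tau-\max(u^0-v)$, and
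\begin{equation}\label{eqmean}
\frac1{\tau V}\int_0^\tau\!\!\int_X\dot\varphi\,\omega^ndt\ge\zeta-\frac C\tau
\end{equation}
with $C$ independent of $\tau$.

Apply Lemma \ref{lemvar} with $h(y)=e^{ky}$, $k>0$, and $\xi=\dot\varphi=G$. Adding the contribution of $\sigma'(t)$, we get
\[
\frac d{dt}\int_Xe^{k\dot\varphi}d\mu=-k^2\int_Xe^{k\dot\varphi}|d\dot\varphi|_L^2\,d\mu-\frac{k\sigma_0}\tau\int_Xe^{k\dot\varphi}\omega^n.
\]
Integrate over $[0,\tau]$. By Jensen's inequality and \eqref{eqmean},
\[
We^{kb}\ge\frac{k\sigma_0}\tau\int_0^\tau\!\!\int_Xe^{k\dot\varphi}\omega^ndt\ge k\sigma_0Ve^{k(\zeta-C/\tau)}.
\]
Choose $k=eW/(\sigma_0V)$ and let $\tau\to\infty$. This gives $b\ge\zeta+1/k$.
\end{proof}

\begin{cor}\label{corbarrier}
Put $\rho=u^{\sigma_0}$. For some $\beta\in(0,1)$, the function $(1-\beta)\rho$ is a barrier.
\end{cor}

\begin{proof}
Fix $s\in(\zeta,\zeta_{\sigma_0})$ and let $A=(\alpha_\rho)_\ac$. The largest eigenvalue of $A+R\Pi$ is at least $R-C$. By Lemma \ref{lemop}\ref{op1} and \ref{op2}, there is a constant $R$ such that, almost everywhere and for all $\Pi$,
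\[
F(A+R\Pi)\ge F^{\sigma_0}(A)-\frac{\sigma_0}{q(A+R\Pi)}\ge s.
\]
Choose $\varepsilon_0>0$ with $\alpha-\varepsilon_0\omega\in\Gamma_{a_0}$, and $\beta$ with $s'=(1-\beta)s+\beta a_0>\zeta$. By concavity and monotonicity, $(1-\beta)A+\beta\alpha-\beta\varepsilon_0I+R\Pi\in\Gamma_{s'}$. So we can take $\varepsilon=\min\{\beta\varepsilon_0,(s'-\zeta)/2\}$.
\end{proof}

\subsection{Estimates along the flow}\label{secest}
Let $\varphi_t$ solve \eqref{eqflow}. Put $\alpha_t=\alpha_{\varphi_t}$, $M(t)=\max_X\varphi_t$ and $\psi_t=\varphi_t-M(t)$. We use Lemma \ref{lemop} with $a=\min F(\alpha_0)-1$. The forms $\alpha_t$ have a uniform lower bound, so $\|\psi_t\|_{L^1}\le C$. Below, constants $C$ may depend on $\varphi_0$ and on the barrier, but not on time. Second order estimates with a singular weight appear in \cite{SW,FLSW,Liu}. Deducing the zeroth order estimate from the second order one follows Weinkove \cite{Wei}.

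\begin{prop}\label{propC2}
Let $\uu$ be a barrier with constants $\varepsilon,R$, and put $N=\kappa/\varepsilon$. Then, for all $t\ge0$,
\[
\psi_t\ge\uu-C,\qquad\lambda_1(\alpha_t)+K\le Ce^{-N\uu}.
\]
\end{prop}

\begin{proof}
Choose $v_0\in\cH$ with $F(\alpha_{v_0})<\zeta+\varepsilon$. By the maximum principle, $\max_X(\varphi_t-v_0)-(\zeta+\varepsilon)t$ is nonincreasing. Fix $\tau>0$. It follows that the function
\[
\phi=\varphi_t-M(\tau)+(\zeta+\varepsilon)(\tau-t)\quad\text{on }X\times[0,\tau]
\]
satisfies $\phi(\cdot,t)\ge\psi_t-C$ and $\phi(\cdot,\tau)=\psi_\tau$. The upper semicontinuous function
\[
H=\log(\lambda_1+K)+\dot\varphi^2+N(\uu-\phi)
\]
attains its maximum at some point $(x_0,t_0)$.

We claim that $\lambda_1(x_0,t_0)\le C$. We may assume $t_0>0$ and $\lambda_1(x_0,t_0)\ge K$. Put $w=\log(\ell+K)+\dot\varphi^2$. At $(x_0,t_0)$ we have
\[
(\partial_t-L)\dot\varphi^2=-2|d\dot\varphi|_L^2\le-2F_1\Bigl|\sum_iF_iB_{ii}\Bigr|^2.
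\]
Together with \eqref{eqell} and Lemma \ref{lemop}\ref{op3}, this gives $(\partial_t-L)w\le\kappa\sum_iF_i$. Let $v=\phi-w/N$. Then $\uu-v$ has a local maximum at $(x_0,t_0)$. So at this point $\alpha_v\in\mathcal B_{\varepsilon,R}$ by Lemma \ref{lemweak}\ref{weak2}. Also $\dot v\le0$, which means $F(\alpha_t)\le\zeta+\varepsilon+\dot w/N$. Let $\Pi$ be the projection onto the first coordinate. By concavity,
\begin{align*}
\zeta+2\varepsilon\le F(\alpha_v-\varepsilon I+R\Pi)&\le F(\alpha_t)-\frac{Lw}N-\varepsilon\sum_iF_i+RF_1\\
&\le\zeta+\varepsilon+RF_1.
\end{align*}
Thus $F_1\ge\varepsilon/R$. As $F(\alpha_t)$ is bounded, the claim follows from Lemma \ref{lemop}\ref{op1}.

Put $D=\max_{X\times[0,\tau]}(\uu-\phi)$ and $f=\phi-\uu+D\ge0$. The claim gives $H\le C+ND$, so
\begin{equation}\label{eqC2}
\lambda_1+K\le Ce^{Nf}.
\end{equation}
It remains to show $D\le C$, since both assertions then follow on setting $t=\tau$.

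Choose $(x_1,t_1)$ with $f(x_1,t_1)=0$, and work at the time $t_1$. By \eqref{eqC2}, $\Delta_\omega\phi<C$ on the closed set $\{f\le1\}$, hence on a neighborhood of it. Since $\Delta_\omega\uu\ge-C$, the function $f_1=\min\{f,1\}$ satisfies $\Delta_\omega f_1\le C$ on that neighborhood, and so on all of $X$. As $-f_1$ is bounded and quasi-psh, $f_1$ lies in $W^{1,2}$ and has essential infimum $0$ on each ball about $x_1$. By the weak Harnack inequality \cite[Theorem 8.18]{GT}, its average over such a ball of small radius $r$ is at most $Cr^2$. Fixing $r$ with $Cr^2\le1/2$, we see that $\{f<1\}$ has volume at least $1/C$. On this set,
\[
\psi_{t_1}\le\phi+C\le\uu-D+1+C\le C+1-D.
\]
The bound on $\|\psi_{t_1}\|_{L^1}$ now gives $D\le C$.
\end{proof}

Now take $\uu=(1-\beta)\rho$ from Corollary \ref{corbarrier}, and let $Z$ be the set of points near which $\exp(-(2n+1)^2N\uu)$ is not integrable. By the H\"ormander--Bombieri theorem \cite[Section 4.4]{Hor}, $Z$ is an analytic set contained in $\{\rho=-\infty\}$. It does not depend on $\varphi_0$. The function $\uu$ need not be locally bounded anywhere, so a further argument is required. It is similar in spirit to the regularity theorem of \cite{BD} for the Monge-Amp\`ere equation.

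\begin{prop}\label{proplocal}
On each compact subset of $X\setminus Z$, the functions $\psi_t$ and all derivatives of $\varphi_t$ of positive order in space and time are bounded uniformly in $t$.
\end{prop}

\begin{proof}
Put $U=\tr_\omega\alpha_t+nK$, so that $\lambda_1+K\le U\le n(\lambda_1+K)$. Summing the computation \eqref{eqell} over all coordinate directions, and using concavity and Lemma \ref{lemop}\ref{op1}, we get
\[
(\partial_t-L)U\le CU\sum_iF_i\le CU^{n+1}.
\]
Take a coordinate ball $\mathbb B=\{|z|<1\}\Subset X\setminus Z$. In real coordinates, $L$ has no lower order terms, and its coefficient matrix lies between $C^{-1}U^{-n}I$ and $CU^nI$. On $\mathbb B\times[\tau,\tau+1]$ put $\eta=1-|z|^2$ and $w=(t-\tau)\eta^2U$. This function vanishes on the parabolic boundary. The parabolic Aleksandrov inequality \cite{Tso} states that
\[
(\max w)^{2n+1}\le C\int_{\mathcal E}\dot w\,\det(-D^2w)\,dz\,dt.
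\]
Here $\mathcal E$ is the set of points at which $\dot w\ge0$ and the tangent plane of $w(\cdot,t)$ lies above its graph on $\mathbb B$.

Since $w\ge0$, on $\mathcal E$ we have $(1-|z|)|Dw|\le w$, and hence $\eta|DU|\le6U$. Therefore, on $\mathcal E$,
\[
(\partial_t-L)w=\eta^2U+(t-\tau)\bigl(\eta^2(\partial_t-L)U-UL\eta^2-4\eta\langle d\eta,dU\rangle_L\bigr)\le CU^{n+1}.
\]
As $\dot w\ge0$ and $D^2w\le0$ there, we get $\dot w+|D^2w|\le CU^{2n+1}$ on $\mathcal E$. By Proposition \ref{propC2},
\[
(\max w)^{2n+1}\le C\int_{\mathbb B}\exp(-(2n+1)^2N\uu)\,dz<\infty.
\]
Thus $U$ is locally bounded on $X\setminus Z$, uniformly in $t$. With the $L^1$ bound, this bounds $\psi_t$ locally. Finally, apply the Evans--Krylov and Schauder estimates to $\varphi_t-M(\tau)$ for $|t-\tau|\le1$.
\end{proof}

\subsection{The convergence to the weak solution}\label{secconv}
By Proposition \ref{proplocal}, every sequence of times tending to infinity has a subsequence along which $\psi_t$ converges, in $L^1(X)$ and in $C^\infty_{\mathrm{loc}}(X\setminus Z)$, to a quasi-psh function $\psi$. The same proposition and \eqref{eqdiss} imply that $d\dot\varphi_t\to0$ locally uniformly on the connected set $X\setminus Z$. So $F(\alpha_\psi)$ equals a constant $s$ there. Then $\psi$ is an $s$-subsolution, and $s\le\zeta$ by Proposition \ref{propsub}.

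\begin{prop}\label{propunique}
If $u$ is a $\zeta$-subsolution, then $u-\psi$ is constant.
\end{prop}

\begin{proof}
Let $L$ and $d\mu$ be associated with $\alpha_\psi$ on $X\setminus Z$. By Fatou's lemma, $\mu(X\setminus Z)\le W$. The form $\Omega_p-s\Omega_q$ in \eqref{eqdiv} is closed, so $\int L\xi\,d\mu=0$ for every distribution $\xi$ with compact support in $X\setminus Z$.

Let $0<\delta<1$. By concavity, $(1-\delta)u+\delta(1-\beta)\rho$ is a barrier with constants $\delta\varepsilon,\delta R$. Proposition \ref{propC2} shows that it is at most $\psi+C_\delta$. Hence
\[
f_\delta:=(1-\delta)u+\delta\rho-\psi\le\delta\beta\rho+C_\delta,
\]
and the right-hand side tends to $-\infty$ at $Z$. The singular parts of $\alpha_u$ and $\alpha_\rho$ are positive and $F$ is concave, so on $X\setminus Z$ we have, as distributions,
\[
Lf_\delta\ge(1-\delta)\zeta+\delta a_0-s\ge-C_0\delta,\qquad C_0=\zeta-a_0>0.
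\]
Fix $b\in\mathbb R$. The function $\xi_\delta=(f_\delta-b)_+$ also satisfies $L\xi_\delta\ge-C_0\delta$, and it has compact support in $X\setminus Z$. Thus $(L\xi_\delta+C_0\delta)d\mu$ is a positive measure of mass at most $C_0\delta W$. Letting $\delta\to0$, we obtain
\[
L(u-\psi-b)_+=0\quad\text{on }X\setminus Z.
\]
By elliptic regularity, the locally quasi-psh function $(u-\psi-b)_+$ is smooth. By the strong maximum principle, it is either positive everywhere or identically zero. Since $b$ is arbitrary, $u-\psi$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmH}]
A $\zeta$-subsolution exists by Proposition \ref{propsub}. By Proposition \ref{propunique}, it is unique up to a constant, and its current $T$ equals $\alpha_\psi$ for every subsequential limit $\psi$ of every solution of the flow. In particular $s=\zeta$, and the whole flow converges as stated.
\end{proof}

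\subsection{The infimum of the energy}\label{secenergy}

\begin{proof}[Proof of Theorem \ref{thmE}\,(1)]
First let $h$ be smooth. By Lemma \ref{lemvar}, $E_h$ is nonincreasing along the flow. Given $\varphi^0_0,\varphi^1_0\in\cH$, let $\varphi^r_t$ be the flow from $(1-r)\varphi^0_0+r\varphi^1_0$ for $0\le r\le1$. It depends smoothly on $r$, and $F(\alpha_{\varphi^r_t})$ is bounded uniformly in $r$ and $t$. Both $\dot\varphi^r$ and $\xi=\partial_r\varphi^r$ are annihilated by $\partial_t-L$. Lemma \ref{lemvar}, the Cauchy--Schwarz inequality and \eqref{eqdiss} give
\[
\int_0^\infty|E_h(\varphi^1_t)-E_h(\varphi^0_t)|\,dt\le C\int_0^1\!\!\int_0^\infty\!\!\int_X|d\dot\varphi^r|_L\,|d\xi|_L\,d\mu\,dt\,dr<\infty.
\]
So the two energies have the same limit. This equality and the monotonicity extend to all convex $h$ by locally uniform approximation. Hence $\lim_tE_h(\varphi^0_t)\le E_h(\varphi^1_0)$ for every $\varphi^1_0\in\cH$.
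\end{proof}

In particular, the push-forward of $d\mu$ by $F(\alpha_t)$ converges weakly to a compactly supported measure $\nu$ on $\mathbb R$, and $\int h\,d\nu=\inf E_h$ for all convex $h$. The definition of $\zeta$ gives $\int(y-\zeta)_+d\nu(y)=0$, so $\nu$ is supported in $(-\infty,\zeta]$.

Recall that $\vol[\gamma]$ is the supremum of $\int_XS_\ac^n$ over the closed positive currents $S\in[\gamma]$, and is zero if there are none. It is positive exactly for big classes \cite{Bou02}, and it is then the maximal non-pluripolar mass in the class \cite{BEGZ}. Every smooth representative $\gamma$ satisfies
\begin{equation}\label{eqMorse}
\vol[\gamma]\le\int_{\{\gamma>0\}}\gamma^n.
\end{equation}
Indeed, in a big class the Monge-Amp\`ere measure of the largest nonpositive $\gamma$-psh function is dominated by $\gamma^n$ restricted to the zero set of that function \cite[Theorem 2.6]{DDL}, and $\gamma\ge0$ on this set.

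\begin{proof}[Proof of Theorem \ref{thmE}\,(2)]
Let $\Phi(s)$ be the first infimum. We have
\begin{equation}\label{eqJMA}
s(s-\Lambda_{\chi_\varphi}\omega)\chi_\varphi^2=(s\chi_\varphi-\omega)^2-\omega^2.
\end{equation}
With \eqref{eqMorse}, this gives $s\Phi(s)\ge(\vol[s\chi-\omega]-V)_+$.

Conversely, suppose $\Phi(s)>bV$ with $b\ge0$. Then every K\"ahler form in $[\chi]$ has a point where $\lambda_1^{-1}+\lambda_2^{-1}+b(\lambda_1\lambda_2)^{-1}<s$. Apply Proposition \ref{propsub} to this mixed Hessian operator. We obtain a positive current $T'\in[\chi]$ such that the operator is at most $s$ on $T'_\ac$. Then $S=sT'-\omega$ is positive and $S_\ac^2\ge(1+sb)\omega^2$. So $\vol[s\chi-\omega]-V\ge sbV$, which proves the first formula.

For $s\ge c_*$, the current $sT-\omega$ shows that $\vol[s\chi-\omega]\ge V$. By \eqref{eqJMA},
\[
\int(-y-s)_+\,d\nu=\Phi(s)-\int(y+s)\,d\nu=\frac{\vol[s\chi-\omega]-[s\chi-\omega]^2}s.
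\]
The second formula follows, since $(y+c_*)^2=2\int_{c_*}^\infty(-y-s)_+\,ds$ on the support of $\nu$.
\end{proof}

\section{The dHYM flow}\label{secD}
Write $\theta_i=\arccot\lambda_i\in(0,\pi)$ and $\theta=\sum_i\theta_i$. In this section,
\[
\Gamma=\{\theta<\pi\},\qquad p+\sqrt{-1}q=\prod_i(\lambda_i+\sqrt{-1}),\qquad F=p/q=\cot\theta.
\]
Then $\cH=\cH_\pi$ and $\zeta=\cot\theta_*$. Changing $\alpha$ in its class, we may assume $0\in\cH$. Again $p$ and $q$ are linear combinations of the $S_k(\lambda)$. Beyond this fact, the proofs of Theorem \ref{thmH} and Theorem \ref{thmE}\,(1) use the form of the operator only through Lemmas \ref{lemop} and \ref{lemexist}. So it suffices to prove these two lemmas.

For $n\ge4$, the concavity of the operator with a small twist goes back to \cite[Lemma 5.6]{GChen}. We give a proof for all $n\ge2$.

\begin{lem}\label{lemconcave}
For $0\le\sigma<1$, the function $F^\sigma=(p+\sigma)/q$ is concave on the convex set $\Gamma$, and $(1-\sigma)F_i\le F_i^\sigma\le F_i$.
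\end{lem}

\begin{proof}
On $\Gamma$ we have
\begin{equation}\label{eqFi}
F_i=\frac{1+F^2}{1+\lambda_i^2}=\frac{\sin^2\theta_i}{\sin^2\theta}=\frac1{q^2}\prod_{j\ne i}(1+\lambda_j^2).
\end{equation}
Also $q_i=\mathrm{Im}\prod_{j\ne i}(\lambda_j+\sqrt{-1})$ satisfies $0<q_i\le q^2F_i$. This gives the bounds on $F^\sigma_i=F_i-\sigma q_i/q^2$.

For the concavity, regard $\lambda$ as a vector with no ordering of its entries, add a variable $\lambda_0$, and consider the polynomial of degree $n$
\[
P(\lambda_0,\lambda)=\mathrm{Im}\prod_{j=0}^n(\lambda_j+\sqrt{-1})+\sigma=\lambda_0q+p+\sigma.
\]
Along a line in the direction $\mathbf 1=(1,\dots,1)$, the product has modulus at least $1$, and its argument decreases from $(n+1)\pi$ to $0$. So $P$ has alternating signs at the $n+1$ points where the argument is an odd multiple of $\pi/2$, and all $n$ of its roots on the line are real. Hence the homogenization of $P$ is hyperbolic in the direction $(\mathbf 1,0)$. By G\r{a}rding's theorem \cite{Gar}, its hyperbolicity cone is convex. Taking an affine slice, we see that
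\[
\mathcal C=\{x\in\mathbb R^{n+1}\mid P(x+t\mathbf 1)>0\text{ for all }t\ge0\}
\]
is convex. If $\theta(\lambda)\ge\pi$, the ray from $(\lambda_0,\lambda)$ meets $\{\theta=\pi\}$, where $q=0$, $p\le-1$ and $P<0$. If $\theta(\lambda)<\pi$, then $P=q(\lambda_0+F^\sigma)$ along the ray, with $q>0$ and $F^\sigma$ increasing. Therefore
\[
\mathcal C=\{(\lambda_0,\lambda)\mid\theta(\lambda)<\pi,\ \lambda_0>-F^\sigma(\lambda)\}.
\]
So $F^\sigma$ is a concave symmetric function on a convex symmetric subset of $\mathbb R^n$. By Davis' theorem \cite{Dav}, the same holds at the level of Hermitian matrices.
\end{proof}

\begin{prop}
Lemmas \ref{lemop} and \ref{lemexist} hold for the dHYM operator.
\end{prop}

\begin{proof}
On $\Gamma$ we have $\theta_i+\theta_j<\pi$, that is, $\lambda_i+\lambda_j>0$, for $i\neq j$. The set $\Gamma_a=\{\theta\le\arccot a\}$ is closed, and $\lambda_n>a$ on it. By \eqref{eqFi}, $F_i\le1$ if $\theta\le\pi/2$, and $F_i\le1+a^2$ otherwise. The last expression in \eqref{eqFi} with $i=n$ then gives $q^2\ge(1+\lambda_1^2)/(1+a^2)$. The rest of \ref{op1} is immediate from \eqref{eqFi}. Lemma \ref{lemconcave} gives \ref{op2} with $\sigma_0=1/2$.

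We prove \ref{op3} using \eqref{eqD2}. For $i\ne j$,
\[
\frac{F_i-F_j}{\lambda_i-\lambda_j}=-F_i\,\frac{\lambda_i+\lambda_j}{1+\lambda_j^2}<0.
\]
If $\lambda_1\ge K=4|a|+1$, then $(\lambda_1+\lambda_i)(\lambda_1+K)\ge(\lambda_1-|a|)(\lambda_1+K)\ge1+\lambda_1^2$. So the off-diagonal terms absorb $F_i|B_{i1}|^2/(\lambda_1+K)$ for all $i\ne1$.

For the diagonal terms, put $y_i=B_{ii}/(1+\lambda_i^2)$ and $Y=\sum_iy_i$. Then
\[
\sum_iF_iB_{ii}=(1+F^2)Y,\qquad
\sum_{i,j}F_{ij}B_{ii}\overline{B_{jj}}=-2(1+F^2)\Bigl(\sum_i\lambda_i|y_i|^2-F|Y|^2\Bigr).
\]
If $s,t>0$ and $s+t<\pi$, then $|y|^2\cot s+|z|^2\cot t\ge|y+z|^2\cot(s+t)$. Indeed, the difference multiplied by $\sin(s+t)$ is
\[
\frac{\sin t}{\sin s}|y|^2+\frac{\sin s}{\sin t}|z|^2-2\cos(s+t)\,\mathrm{Re}(y\bar z)\ge0.
\]
By induction, $\sum_{i\ge2}\lambda_i|y_i|^2\ge\cot(\theta-\theta_1)|Y-y_1|^2\ge F|Y-y_1|^2$. Since $F\ge a\ge-\lambda_1/4$, we obtain
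\[
\sum_i\lambda_i|y_i|^2-F|Y|^2\ge(\lambda_1+F)|y_1|^2-2|F||Y||y_1|\ge\frac{\lambda_1}2|y_1|^2-\frac{4F^2}{\lambda_1}|Y|^2.
\]
Using $1+\lambda_1^2\le\lambda_1(\lambda_1+K)$ and $4F^2\le(1+F^2)^2$, we conclude that
\begin{align*}
\sum_{i,j}F_{ij}B_{ii}\overline{B_{jj}}+\frac{F_1|B_{11}|^2}{\lambda_1+K}
&\le\frac{8F^2(1+F^2)}{\lambda_1}|Y|^2\\
&\le2(\lambda_1+K)F_1\Bigl|\sum_iF_iB_{ii}\Bigr|^2.
\end{align*}
This proves \ref{op3}.

For Lemma \ref{lemexist}, note that $G=F^\sigma$ is concave and $G_i\le1+a^2$. So \eqref{eqell} gives $(\partial_t-L)\ell\le C(\lambda_1+K)$, and the maximum principle yields $\lambda_1+K\le Ce^{Ct}$. (For $\sigma=\delta=0$, long-time existence is due to \cite{FYZ}.)
\end{proof}

This completes the proofs of Theorem \ref{thmD} and Theorem \ref{thmE}\,(1). From now on $n=2$. In this case
\begin{equation}\label{eqDMA}
(F-s)\,d\mu=(\alpha_\varphi-s\omega)^2-(1+s^2)\omega^2,\qquad d\mu=2\alpha_\varphi\wedge\omega,
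\end{equation}
and $\Gamma_s=\{A>sI\mid\det(A-sI)\ge1+s^2\}$.

\begin{proof}[Proof of Theorem \ref{thmE}\,(3)]
Let $\Phi(s)$ be the first infimum. The lower bound follows from \eqref{eqMorse} and \eqref{eqDMA}. Suppose $\Phi(s)>bV$ with $b\ge0$. Then for every $\varphi\in\cH$ there is a point where $F-b/q>s$. Observe that
\[
F-\frac bq=\frac{\lambda_1\lambda_2-1-b}{\lambda_1+\lambda_2}=\sqrt{1+b}\,\cot\theta_{\sqrt{1+b}\,\omega},
\]
and that $\cH=\{\varphi\mid\alpha_\varphi\wedge\omega>0\}$ does not change when $\omega$ is rescaled. So Proposition \ref{propsub} for $\sqrt{1+b}\,\omega$ gives a positive current $S\in[\alpha-s\omega]$ with $S_\ac^2\ge(1+s^2+b)\omega^2$. This proves the first formula.

For $s\le\zeta$, the current $T-s\omega$ shows that
\begin{equation}\label{eqvol}
\vol[\alpha-s\omega]\ge(1+s^2)V.
\end{equation}
Hence $\int(s-y)_+d\nu=\Phi(s)-\int(y-s)d\nu=\vol[\alpha-s\omega]-[\alpha-s\omega]^2$. Integrating over $s\le\zeta$ gives the second formula.
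\end{proof}

\begin{proof}[Proof of Corollary \ref{corD}]
Since $\Phi(\zeta)=0$, equality holds in \eqref{eqvol} at $s=\zeta$. If \eqref{eqvol} holds at some $s$, then it is strict at every $s'<s$, because $\vol^{1/2}$ is superadditive on big classes and $\sqrt{1+s^2}+s-s'>\sqrt{1+s'^2}$. So $\zeta$ is the largest number satisfying \eqref{eqvol}, and the only one giving equality.

By \cite[Theorem 1.10]{DMS}, the cotangent of the minimal angle is
\[
\zeta'=\sup_D\frac{([\alpha]-D)^2-[\omega]^2}{2([\alpha]-D)\cdot[\omega]},
\]
where $D$ runs over the effective $\mathbb R$-divisors for which the denominator is positive. Moreover, there is a unique closed current $T'\ge\zeta'\omega$ in $[\alpha]$ with $\langle(T'-\zeta'\omega)^2\rangle=(1+\zeta'^2)\omega^2$. The existence of $T'$ gives \eqref{eqvol} at $\zeta'$, so $\zeta'\le\zeta$. Conversely, let $[\alpha-\zeta\omega]=\mathcal P+D$ be the Zariski decomposition \cite{Bou04}, with $\mathcal P$ nef, $D$ effective and $\mathcal P^2=(1+\zeta^2)V$. The Hodge index theorem gives $([\alpha]-D)\cdot[\omega]\ge(\sqrt{1+\zeta^2}+\zeta)V>0$, and the quotient for this $D$ equals $\zeta$. Hence $\zeta'=\zeta$ and $T'=T$.

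Finally, the big class $[\alpha-\zeta\omega]$ contains a current $S\ge4\varepsilon\omega$, for some $\varepsilon>0$, whose potential is locally bounded outside the non-K\"ahler locus \cite{Bou04}. By the description of $\Gamma_s$ above, a potential of $S+\zeta\omega$ is a barrier as soon as $\varepsilon R\ge1+(\zeta+2\varepsilon)^2$. Proposition \ref{propC2} and the Evans--Krylov theorem then give smooth convergence outside that locus.
\end{proof}

\end{document}
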